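\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Galois groups of two-step flags]{On the Galois group of the two-step flags\\ in a general quiver representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

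\section{Introduction}
When the reference flags of a Schubert problem move along a loop, its solutions are permuted. These permutations form the Galois group of the problem. Vakil \cite{V} showed that on Grassmannians this group often contains the alternating group, and he recorded examples, starting with one of Derksen, where it is much smaller. Sottile and White \cite{SW} proved double transitivity for several families on Grassmannians. In \cite{MSW} it is observed that every known Schubert Galois group is either the full symmetric group or not doubly transitive. Small Galois groups also occur on other flag manifolds \cite{RSSS}, and the survey \cite{SY} lists the determination of the possible groups as an open problem.

The question can be posed for any quiver $Q$ without oriented cycles. We work over $\C$. Let $\alpha=\beta_1+\beta_2+\beta_3$ be a sum of dimension vectors with
\begin{equation}\label{eqzero}
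\langle\beta_1,\beta_2\rangle+\langle\beta_1,\beta_3\rangle+\langle\beta_2,\beta_3\rangle=0,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the Euler form. For a general representation $V$ of dimension $\alpha$, the chains of subrepresentations
$$
0=E_0\subseteq E_1\subseteq E_2\subseteq E_3=V,\qquad \dim E_i/E_{i-1}=\beta_i,
$$
form a finite set $\Omega$. Let $N$ be its cardinality. For $\beta_2=0$, Derksen, Schofield and Weyman \cite{DSW} identified $N$ with the dimension of a space of semi-invariants. We assume throughout that $N>1$, and we study the monodromy group $\Gamma$, a transitive group of permutations of $\Omega$. Star-shaped quivers give the Galois groups of all Schubert problems on all two-step flag manifolds $\Fl(r_1,r_2;n)$, with any number of conditions (see Section~\ref{sec6}).

\begin{theorem}\label{theo1}
If $\Gamma$ is primitive, then it is one of the following:
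\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item the symmetric group $S_n$, acting on the $k$-element subsets of an $n$-element set;
\item the Weyl group of type $D_n$, with $n\geq5$ odd, acting on the $2^{n-1}$ weights of a half-spin representation;
\item the Weyl group of type $E_6$, acting on the $27$ weights of a minuscule representation.
\end{enumerate}
In particular, $\Gamma=S_N$ whenever $\Gamma$ is doubly transitive, or $\Gamma$ contains the alternating group, or $N$ is prime.
\end{theorem}

The usual way to obtain a symmetric group is to find a degeneration in which exactly two solutions collide \cite{H}. In our situation many pairs may collide at once, even over a general point of a branch divisor. The next theorem takes the place of the transposition. For $a,c\in\Omega$ put
$$
\kappa(a,c)=\sum_{i,j=1}^{2}\dim_\C(a_i\cap c_j),
$$
where $a_1\subseteq a_2$ and $c_1\subseteq c_2$ are the members of the two flags. This function is symmetric and $\Gamma$-invariant.

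\begin{theorem}\label{theo2}
Let $\sigma\in\Gamma$ be the local monodromy at a general point of a branch divisor. Then $\sigma$ has order $2$, and the set of flags that it moves is a disjoint union $H\sqcup\sigma H$ such that
\begin{equation}\label{eqpol}
\kappa(a,c)>\kappa(a,\sigma c)\qquad\text{for all }a,c\in H.
\end{equation}
\end{theorem}

Thus $\sigma$ behaves like a mirror: two flags on the same side of it are closer to each other than either is to the image of the other. We prove that $\sigma^2=1$ in Section~\ref{sec3}, and we prove (\ref{eqpol}) in Section~\ref{sec4}. Both proofs view the conormal vector of the branch divisor as a nilpotent Higgs field, as in the work of Laumon \cite{La} and Lusztig \cite{Lu}. In Section~\ref{sec5} the Perron--Frobenius theorem turns $\sigma$ into an actual reflection. This gives Theorem~\ref{theo1}, and also a decomposition of the covering in the imprimitive case (Theorem~\ref{theotower}).

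These results do not settle the whole problem. Our proofs use the fact that there are only three subquotients, and we do not treat longer flags. Theorem~\ref{theotower} allows steps that are unramified in codimension one, and we do not determine their groups. We also do not know whether cases (b) and (c) occur.

\section{Basic Notation}\label{sec2}
An arrow $a$ of $Q$ goes from $ta$ to $ha$, and
$\langle\beta,\gamma\rangle=\sum_x\beta(x)\gamma(x)-\sum_a\beta(ta)\gamma(ha)$.
Let $\VV=\bigoplus_x\C^{\alpha(x)}$. All subspaces of $\VV$ will be graded by the vertices. Put $R=\Rep(Q,\alpha)$ and $G=\prod_x\GL(\alpha(x))$, and let $\g$ be the Lie algebra of $G$.

An element $v\in R$ is a family of maps $v(a):\C^{\alpha(ta)}\to\C^{\alpha(ha)}$. An element $\xi\in R^*$ is a family of maps $\xi(a)$ in the opposite direction, and the pairing is $(\xi,v)=\sum_a\operatorname{tr}\xi(a)v(a)$. For a subspace $U$ we write $vU=\sum_av(a)U$, and likewise $\xi U$. Products with $z\in\g$ are taken arrow by arrow, so that
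$$
(\xi,zv)=(\xi z,v),\qquad(\xi,vz)=(z\xi,v).
$$
The Lie algebra acts by $[z,v]=zv-vz$. A \emph{Higgs field} on $V\in R$ is an element of $R^*$ that annihilates $[\g,V]$. The Higgs fields form the space $\Ext_Q(V,V)^*$.

Let $E$ be a flag of subspaces of $\VV$ of type $(\beta_1,\beta_2,\beta_3)$. We denote by $\p_E\subseteq\g$ and $Y_E\subseteq R$ the spaces of elements that preserve $E$. The annihilator of $Y_E$ is
$$
\n_E=\{\xi\in R^*\mid \xi E_i\subseteq E_{i-1}\text{ for }i=1,2,3\}.
$$
Both $Y_E$ and $\n_E$ are stable under left and right multiplication by $\p_E$. The incidence variety
$$
Z=\{(V,E)\mid V\in Y_E\}
$$
is a homogeneous vector bundle over a product of flag manifolds, and the projection $q:Z\to R$ is proper. Condition (\ref{eqzero}) says that $\dim Z=\dim R$. (See \cite{S} for subrepresentations, and \cite{F} for flags.) At a point $(V,E)$ we have
$$
\operatorname{im}dq=[\g,V]+Y_E,\qquad \ker dq\cong\{z\in\g/\p_E\mid[z,V]\in Y_E\}.
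$$
So the annihilator of $\operatorname{im}dq$ consists of the Higgs fields in $\n_E$. Along the fiber $Y_E$ of the bundle, the Jacobian of $q$ is the polynomial
$$
\Phi(V)=\det\big([\,\cdot\,,V]:\g/\p_E\to R/Y_E\big).
$$

A \emph{branch divisor} is a component $D$ of the set of critical values of $q$ that has codimension one in $R$. It is $G$-stable. Since $R$ is simply connected, $\Gamma$ is generated by the conjugates of the local monodromies around the branch divisors. We call these conjugates \emph{inertia elements}.

Until the end of Section~\ref{sec4}, we fix a branch divisor $D$, a general point $V\in D$, and an equation $\Delta$ of $D$. We put $\xi=d\Delta(V)$, which is a Higgs field on $V$. Because $Z$ is irreducible, the fiber $q^{-1}(V)$ is finite. Near each of its points $(V,E)$ there are analytic coordinates in which
\begin{equation}\label{eqlocal}
q(s,w)=(s^e,w),\qquad \Delta\circ q=s^e.
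\end{equation}
We call $E$ \emph{ramified} if $e\geq2$. In that case $\xi\in\n_E$, and $\ker dq$ is spanned by $\partial/\partial s$. Let $z\in\g$ represent this vector, and put
$$
\delta=[z,V]\in Y_E .
$$
The differential of $\Phi$ at $V$ is a nonzero multiple of the functional
\begin{equation}\label{eqdphi}
v\mapsto(\xi,[z,v])=(\xi z-z\xi,v),\qquad v\in Y_E.
\end{equation}
The vector $\partial/\partial s$ is the sum of the infinitesimal action of $z$ and the vector $-\delta$ along $Y_E$. The Jacobian is $s^{e-1}$ times a unit. Therefore
\begin{equation}\label{eqcrit}
e=2\ \Longrightarrow\ (\xi z-z\xi,\delta)\neq0,\qquad\quad
e\geq3\ \Longrightarrow\ \xi z-z\xi\in\n_E.
\end{equation}

\section{The computation of the ramification index}\label{sec3}
\begin{proposition}\label{prop3}
Every ramified flag has $e=2$.
\end{proposition}

We begin with a lemma about pairs of subrepresentations. Let $\cP$ be the scheme of triples $(X,U_1,U_2)$, where $X$ is a representation and $U_1,U_2$ are subrepresentations, all of fixed dimensions. Fix a point of $\cP$, and put $A=U_1\cap U_2$ and $B=X/(U_1+U_2)$. Let $\cP^\circ$ be the subscheme on which $X/(U_1+U_2)$ is flat of this dimension.

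\begin{lemma}\label{lem4}
The scheme $\cP^\circ$ is smooth. At the given point,
$$
T\cP/T\cP^\circ\cong\Hom(A,B),\qquad \dim\cP\geq\dim\cP^\circ+\langle\dim A,\dim B\rangle.
$$
\end{lemma}
\begin{proof}
Let $\p_i\subseteq\g$ and $Y_i\subseteq R$ be the stabilizers of $U_i$, where $\g$ and $R$ now refer to $X$. The scheme $\cP^\circ$ is a vector bundle with fiber $Y_1\cap Y_2$ over an orbit of pairs of subspaces. The normal space of this orbit is $\g/(\p_1+\p_2)$. The map
$$
[\,\cdot\,,X]:\g/(\p_1+\p_2)\to R/(Y_1+Y_2)
$$
is the standard complex with cohomology $\Hom(A,B)$ and $\Ext(A,B)$. The scheme $\cP$ is locally defined by
$$\operatorname{codim}Y_1+\operatorname{codim}Y_2=\operatorname{codim}(Y_1\cap Y_2)+\operatorname{codim}(Y_1+Y_2)$$
equations, and this gives the inequality. A tangent vector to $\cP$ is a triple $(v,g_1,g_2)$ with $g_i\in\g/\p_i$ and $v-[g_i,X]\in Y_i$. Sending it to $g_1-g_2$ gives a surjection onto $\Hom(A,B)$ with kernel $T\cP^\circ$.
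\end{proof}

Next we need a category in which $\xi$ is a morphism and the Auslander--Reiten translation $\tau$ is exact. Form $Q'$ by adding to $Q$ a new source, with two arrows to every vertex of $Q$. A nonzero representation of $Q$ has a simple quotient, and this quotient embeds in a Kronecker module of dimension $(1,1)$, which is regular for $Q'$. Hence no nonzero preinjective representation of $Q'$ is supported on $Q$.

Let $\cH\subseteq D^b(\C Q')$ be the additive subcategory generated by the preprojective modules, the regular modules, and the shifts $X[-1]$ of the preinjective modules $X$. It is the heart obtained by tilting at a split torsion pair \cite{HRS}. It is therefore abelian, and it contains all representations of $Q$. The functor $\tau$ is an autoequivalence of $\cH$. Serre duality gives
\begin{equation}\label{eqserre}
\Hom(X,\tau X')=\Ext^1(X',X)^*,\qquad \Ext^2(X,X')=0
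\end{equation}
for $X,X'\in\cH$. A high power of $\tau^{-1}$ takes any finite diagram in $\cH$ to a diagram of modules without preinjective summands, and the absence of such summands is an open condition. So flat families and local moduli in $\cH$ are those of quiver representations. In particular, Lemma~\ref{lem4} applies in $\cH$ and in its opposite category.

By (\ref{eqserre}), a Higgs field is a morphism $\xi:V\to\tau V$. By functoriality, it lies in $\n_E$ if and only if $\xi(E_i)\subseteq\tau E_{i-1}$ for all $i$. The construction by successive extensions in the next proof is modeled on the Jordan stratification of nilpotent Higgs sheaves (see \cite{B}).

\begin{proof}[Proof of Proposition~\ref{prop3}]
Let $\Sigma$ be the scheme of triples consisting of a point of $Z$ and a Higgs field that annihilates the image of $dq$. By (\ref{eqlocal}), near our point $(V,E,\xi)$ it is isomorphic to $\C^*\times\{s^{e-1}=0\}$. So $\Sigma_{\rm red}$ is smooth, and $T\Sigma_{\rm red}$ has codimension at most one in $T\Sigma$.

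Define subobjects of $V$ in $\cH$ by
\begin{gather*}
K=\ker\xi,\qquad J=\tau^{-1}\xi(V),\qquad I=\tau^{-1}\xi(E_2),\qquad I_0=\tau^{-1}\xi(J),\\
M=J\cap K,\qquad L=E_2\cap K.
\end{gather*}
Then $J\subseteq E_2$, and
$$
I_0\subseteq I\subseteq M\subseteq L\subseteq K,\qquad I\subseteq E_1\subseteq L.
$$
Put
$$
A=(E_1\cap J)/I,\qquad B=L/(E_1+M).
$$
Let $\Sigma_1\subseteq\Sigma$ be the subscheme on which $V/J$, $V/(J+K)$ and $V/(E_2+K)$ are flat. Let $\Sigma_2$ be the subscheme on which $V/J$, $V/(J+K)$ and $V/(E_1+J)$ are flat. Put $\Sigma_0=\Sigma_1\cap\Sigma_2$. Our point is general in $\Sigma_{\rm red}$, so all three subschemes contain $\Sigma_{\rm red}$ near it.

We claim that the morphism of moduli stacks that sends a point of $\Sigma_1$ to the triple
\begin{equation}\label{eqtriple}
(X,U_1,U_2)=(L/I,\ E_1/I,\ M/I)
\end{equation}
is smooth. The only condition on $E_1$ is that it lies between $I$ and $L$. So it suffices to reconstruct $(V,E_2,\xi)$ from $M/I\subseteq L/I$ by smooth choices. There are four:
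\begin{enumerate}
\item objects $I_0\subseteq I$ and $K/L$, and extensions that produce the chain $I_0\subseteq I\subseteq M\subseteq L\subseteq K$;
\item an extension $0\to M\to J\to\tau I_0\to0$;
\item an extension $0\to L\to E_2\to\tau I\to0$, with an identification of its restriction to $\tau I_0$ with the pushout of (2);
\item an extension $0\to K\to V\to\tau J\to0$, with an identification of its restriction to $\tau I$ with the pushout of (3).
\end{enumerate}
A point of $\Sigma_1$ gives such data, the three surjections being induced by $\xi$. Conversely, such data give inclusions $J\subseteq E_2\subseteq V$ and a morphism $\xi:V\to\tau J\subseteq\tau V$ with the required properties. The obstruction to deforming an extension, with or without a prescribed restriction to a subobject, lies in an $\Ext^2$ group. These groups vanish, and the claim follows.

The subscheme $\Sigma_0$ is the inverse image of $\cP^\circ$ under (\ref{eqtriple}). By Lemma~\ref{lem4} it is smooth, so $\Sigma_0=\Sigma_{\rm red}$ near our point. Since $\dim\Sigma_1=\dim\Sigma_0$, the lemma also gives
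$$
T\Sigma_1/T\Sigma_0\cong\Hom(A,B),\qquad \dim\Hom(A,B)\leq\dim\Ext^1(A,B).
$$
Now apply the same argument in the opposite category. This exchanges $\Sigma_1$ and $\Sigma_2$. It preserves the subquotient $B$, and it replaces $A$ by
$$\xi^{-1}(\tau E_1)/(E_2+K)\cong\tau A.$$
We obtain
$$
T\Sigma_2/T\Sigma_0\cong\Hom(B,\tau A),\qquad \dim\Hom(B,\tau A)\leq\dim\Ext^1(B,\tau A).
$$
By (\ref{eqserre}), the two inequalities say that $\Hom(A,B)$ and $\Hom(B,\tau A)$ have the same dimension. They are independent subspaces of $T\Sigma/T\Sigma_0$, which has dimension at most one. Hence
\begin{equation}\label{eqvanish}
\Hom(A,B)=\Hom(B,\tau A)=0.
\end{equation}

Suppose that $e\geq3$. By (\ref{eqcrit}), keeping $V$ and $\xi$ fixed and moving $E$ by $z$ gives a tangent vector to $\Sigma$. This vector is $\partial/\partial s$, so it is not tangent to $\Sigma_{\rm red}$. The element $z$ induces compatible morphisms $z_i:E_i\to V/E_i$ for $i=1,2$. The condition $\xi z-z\xi\in\n_E$ reads
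$$
z_1(E_1)\subseteq K/E_1,\qquad z_2(J)=0,\qquad \xi z_2=\tau(z_1)\xi:E_2\to\tau(V/E_1).
$$
The first two relations show that $z_1(E_1\cap J)\subseteq L/E_1$. The third shows that $z_1(I)\subseteq(J+E_1)/E_1$. So the induced map $E_1\cap J\to V/(E_1+J)$ factors through a morphism $A\to B$, and it is zero by (\ref{eqvanish}). This means that $V/(E_1+J)$ stays flat along our tangent vector. Dually, so does $V/(E_2+K)$. The objects $J$ and $K$ do not move. Thus the vector is tangent to $\Sigma_0=\Sigma_{\rm red}$, a contradiction.
\end{proof}

\section{Pairs of ramified flags}\label{sec4}
In this section we return to subspaces of $\VV$. The commutator $\xi z-z\xi$ is the differential of the Jacobian. We will use the anticommutator to tell the two sides of the mirror apart.

\begin{lemma}\label{lem5}
Let $E$ be a ramified flag, and put $\zeta=\xi z+z\xi$.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
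\item Both $\xi z$ and $z\xi$ annihilate $[\p_E,V]$.
\item $(\zeta,\delta)=0$.
\item $\zeta\notin\n_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $g\in\p_E$ we have $z[g,V]=[zg,V]-\delta g$ and $[g,V]z=[gz,V]-g\delta$. All terms on the right are annihilated by $\xi$, which proves (a). Part (b) follows from $z\delta+\delta z=[z^2,V]$.

By (b), Proposition~\ref{prop3} and (\ref{eqcrit}), we have $(\xi z,\delta)\neq0$. Suppose that $\zeta\in\n_E$. Then
$$
\xi zE_1=0,\qquad z\xi\VV\subseteq E_2.
$$
Because $zV-Vz=\delta$ preserves $E$, the subspaces
$$
C=\{m\in E_2\mid zm\in E_2\},\qquad S=E_1+zE_1
$$
are subrepresentations of $V$. They satisfy $\xi\VV\subseteq C$ and $\xi S=0$.

Choose a complement $C'$ of $C\cap E_1$ in $C$. There is an element of $\p_E$ that vanishes on $E_1$, has image in $E_2$, and equals $-z$ on $C'$. Adding it to $z$ gives another representative of $\partial/\partial s$, and changes neither $C$, nor $S$, nor the assumption on $\zeta$. So we may assume that $zC\subseteq S$. Then $\delta C\subseteq S\cap E_2$. On $S\cap E_2$ we have $\xi z=\zeta$, so $\xi z(S\cap E_2)\subseteq E_1$. It follows that for every arrow $a$ the operator $\xi(a)z\delta(a)$ maps
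$$
\VV\to C\to E_1\to0.
$$
It is nilpotent, so it has trace zero. This contradicts $(\xi z,\delta)\neq0$.
\end{proof}

The \emph{relative position} of two flags $E,E'$ is the list of the dimension vectors of the spaces $E_i\cap E'_j$. Pairs in a given relative position form one $G$-orbit. So the corresponding locally closed subvariety $W$ of $Z\times_RZ$ is a vector bundle over an orbit, with fiber $Y_E\cap Y_{E'}$. In particular it is smooth and irreducible.

\begin{proposition}\label{prop6}
Let $E,E'$ be ramified flags in $V$, and let $W$ be the variety of their relative position. Then $W\to R$ is dominant.
\end{proposition}
\begin{proof}
Write $Y=Y_E$ and $Y'=Y_{E'}$, and suppose that $W\to R$ is not dominant. There are finitely many relative positions and $V$ is general in $D$, so the image of $W$ is dense in $D$. The fiber over $V$ is finite. Hence $(V,E,E')$ is a general point of $W$, and $W\to D$ is \'etale there. The first projection then maps $W$ into the ramification divisor, and it is \'etale onto that divisor at our point. By (\ref{eqdphi}), the element $\psi=\xi z-z\xi$ satisfies
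\begin{equation}\label{eqker}
\{v\in Y\mid(\psi,v)=0\}=[\p_E,V]+(Y\cap Y').
\end{equation}
We will show that $z\xi$ annihilates $Y\cap Y'$.

Put $C_i=E_i\cap E_i'$ and $S=E_1+E_1'$. Since $\xi\in\n_E\cap\n_{E'}$, we have
$$
\xi S=0,\qquad\xi\VV\subseteq C_2,\qquad\xi C_2\subseteq C_1.
$$
By (\ref{eqker}) we have $\psi\in\n_E+\n_{E'}$, so $\psi C_1=0$ and $\psi C_2\subseteq S$. Consequently
\begin{equation}\label{eqtwo}
\xi zC_1=0,\qquad z\xi C_2\subseteq C_2+S.
\end{equation}
Thus $z\xi$ induces a family of maps $\varphi$ on the subquotient $X=(C_2+S)/S$ of $V$.

Choose a decomposition $\VV=\bigoplus_{i,j=1}^3\VV_{ij}$ that splits both flags. The restriction of an element of $R^*$ to $Y\cap Y'$ is given by its blocks $\VV_{ij}\to\VV_{kl}$ with $i\leq k$ and $j\leq l$. These blocks are the same for $\xi z$ and for $z\xi$. Those of $z\xi$ vanish unless $i,j\geq2$, and those of $\xi z$ vanish unless $k,l\leq2$. Only the block $\VV_{22}\to\VV_{22}$ remains, and it is $\varphi$. By Lemma~\ref{lem5}(a), applied to $\p_E\cap\p_{E'}$, it is a Higgs field on $X$.

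The subspace $I=\{m\in C_1\mid zm\in C_2+S\}$ is a subrepresentation of $V$, and $U=(zI+S)/S$ is a subrepresentation of $X$. Both facts follow from $\delta C_1\subseteq S$. By (\ref{eqtwo}) we have $\xi C_2\subseteq I$, and
$$
\varphi X\subseteq U,\qquad\varphi U=0.
$$
So $\varphi$ is an element of $\Ext_Q(U,X/U)^*$. Now $X$ is a general representation of its dimension, because $V$ is general in $Y\cap Y'$. By generic smoothness of the incidence maps, a general representation satisfies $\Ext_Q(U,X/U)=0$ for all of its subrepresentations $U$. Therefore $\varphi=0$.

We have shown that $z\xi$ annihilates $Y\cap Y'$, and hence so does $\zeta=\psi+2z\xi$. By Lemma~\ref{lem5}(a) and (\ref{eqker}), the restriction of $\zeta$ to $Y$ is a multiple of that of $\psi$. Since $(\zeta,\delta)=0$ and $(\psi,\delta)\neq0$, this multiple is zero. This contradicts Lemma~\ref{lem5}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
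By Proposition~\ref{prop3}, $\sigma$ has order $2$. At a ramified flag $E$, the coordinate $s=s_E$ of (\ref{eqlocal}) is a square root of $\Delta$, so it is determined up to sign. We will choose these signs coherently.

We have $T_VD=[\g,V]+Y_E$ and $[\g,V]\cap Y_E=[\p_E,V]+\C\delta$. By Lemma~\ref{lem5}, there is a unique linear form $\theta_E$ on $T_VD$ that vanishes on $[\g,V]$ and agrees with $\xi z+z\xi$ on $Y_E$, and this form is nonzero. It does not depend on the representative $z$ of $\partial/\partial s_E$. It changes sign when $s_E$ does.

Let $E,E'$ be ramified. Near $(V,E,E')$, the variety $Z\times_RZ$ is the union of the two smooth branches $s_E=s_{E'}$ and $s_E=-s_{E'}$. By Proposition~\ref{prop6}, the smooth variety $W$ coincides locally with one of them. Suppose that the signs are such that it is the first. The vector $\partial/\partial s_E+\partial/\partial s_{E'}$ is then tangent to the fiber of $W\to R$. So a single element $z\in\g$ represents both $\partial/\partial s_E$ and $\partial/\partial s_{E'}$. It follows that $\theta_E$ and $\theta_{E'}$ agree on $[\g,V]+(Y_E\cap Y_{E'})$. This space is the image of the differential of $W\to R$, which is all of $T_VD$. Hence $\theta_E=\theta_{E'}$.

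Thus the nonzero forms $\theta_E$ are all equal up to sign, and we may choose the $s_E$ so that they are equal. With this choice, $W$ is the branch $s_E=s_{E'}$ for every pair $E,E'$.

Take the base point near $V$, with $\Delta=\varepsilon^2\neq0$. Let $H$ consist of the solutions with $s_E=\varepsilon$, one for each ramified flag $E$. Then $\sigma H$ consists of those with $s_E=-\varepsilon$, and $\sigma$ fixes all other solutions. Let $a,c\in H$ lie near $E,E'$. The pair $(a,c)$ lies on $W$, so $\kappa(a,c)=\kappa(E,E')$. The pair $(a,\sigma c)$ is close to $(E,E')$ but is in a different relative position. Dimensions of intersections are upper semicontinuous, so $\kappa(a,\sigma c)<\kappa(E,E')$.
\end{proof}

\section{Reflection groups}\label{sec5}
Inequalities like (\ref{eqpol}) are familiar from two-point rearrangement and reflection positivity. M\"unch \cite{M} classified graphs that have a mirror for every edge, and his list also consists of Weyl group orbits. We argue directly.

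\begin{lemma}\label{lem7}
Let $B\subseteq\Omega$ be a block, with stabilizer $\Gamma_B$. Let $\Gamma_B^\circ$ be the normal subgroup of $\Gamma_B$ generated by the inertia elements that it contains. If $\Gamma_B^\circ$ acts nontrivially on $B$, then $\R^B$ has a $\Gamma_B$-stable subspace $U$ on which $\Gamma_B^\circ$ acts as a nontrivial reflection group.
\end{lemma}
\begin{proof}
View $\kappa$ as a symmetric operator on $\R^B$. It commutes with $\Gamma_B$. Let $\sigma\in\Gamma_B$ be an inertia element that acts nontrivially on $B$. Restriction identifies the functions $f$ satisfying $\sigma f=-f$ with $\R^{H\cap B}$. On this space, $\kappa$ acts by the matrix
$$
\big(\kappa(a,c)-\kappa(a,\sigma c)\big)_{a,c\in H\cap B}.
$$
Its entries are positive by Theorem~\ref{theo2}. By the Perron--Frobenius theorem, its largest eigenvalue $\lambda_\sigma$ is simple.

Let $\lambda$ be the largest of the numbers $\lambda_\sigma$, and let $U$ be the $\lambda$-eigenspace of $\kappa$ in $\R^B$. The $(-1)$-eigenspace of $\sigma$ in $U$ has dimension $1$ if $\lambda_\sigma=\lambda$, and dimension $0$ otherwise. So each generator of $\Gamma_B^\circ$ acts on $U$ trivially or as a reflection, and at least one acts as a reflection.
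\end{proof}

The next lemma serves only to rule out noncrystallographic groups.

\begin{lemma}\label{lem8}
Every irreducible constituent of the $\Gamma$-module $\C^\Omega$ has a rational-valued character.
\end{lemma}
\begin{proof}
Consider the direct images on $R$ of the constant sheaves on the incidence varieties of flags, of any length, whose subquotients are each supported at one vertex. Lusztig proved that, in the Grothendieck group, every simple perverse summand of such a complex is an integral combination of shifts of such complexes (\cite{Lu}; see also \cite[Section 12.6]{Lu2}).

Since $Q$ has no oriented cycles, each $E_i/E_{i-1}$ has a canonical filtration by vertices once an admissible order of the vertices is fixed. So $Z$ is one of these incidence varieties. Restrict to a dense open subset of $R$ over which all of these maps are fibrations. We find that the character of a constituent of $\C^\Omega$ is an integral combination of the characters of the fundamental group on the cohomology groups of the fibers. These representations are defined over $\mathbb Q$.
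\end{proof}

\begin{proposition}\label{prop9}
There are an irreducible Weyl group $\mathsf W$, a surjection $\Gamma\to\mathsf W$, and a $\Gamma$-equivariant map $\mu$ from $\Omega$ onto the orbit of a nonzero vector in the reflection representation of $\mathsf W$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem7} with $B=\Omega$, so that $\Gamma_B^\circ=\Gamma$. Choose a nontrivial irreducible summand $U'$ of $U$. The image $\mathsf W$ of $\Gamma$ in $\GL(U')$ is an irreducible finite reflection group. Its reflection representation is absolutely irreducible, so its character is rational by Lemma~\ref{lem8}. Hence the product of any two reflections has order $1,2,3,4$ or $6$, and $\mathsf W$ is a Weyl group. Let $\mu(a)$ be the orthogonal projection to $U'$ of the characteristic function of $a$. These vectors form one orbit, and they span $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
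The fibers of $\mu$ are blocks, and $\mu$ is not constant. If $\Gamma$ is primitive, then $\mu$ is injective and $\Gamma=\mathsf W$. The stabilizer of a vector is a parabolic subgroup, and here it is a maximal subgroup. So, up to scaling, $\Omega$ is the orbit of a fundamental weight $\omega$.

If $-\omega$ lies in the orbit, then $\{\omega,-\omega\}$ is a block. Then $N=2$, and we are in case (a). Otherwise $\omega$ is not fixed by the opposition involution of the Dynkin diagram. In type $A$ this gives (a), and in type $D$ it gives (b). The only other possible type is $E_6$, where the stabilizer has type $D_5$ or $A_1\times A_4$. The first gives (c). The second is not maximal, because it lies in a reflection subgroup of type $A_1\times A_5$.

A doubly transitive group is primitive. For such a group, $\kappa$ is constant on pairs of distinct flags, so (\ref{eqpol}) forces $|H|=1$. Then $\Gamma$ contains a transposition and equals $S_N$. A transitive group of prime degree is also primitive. Neither $2^{n-1}$ for $n\geq5$, nor $27$, nor $\binom nk$ for $2\leq k\leq n-2$ is prime, so again $\Gamma=S_N$. Finally, if $\Gamma$ contains the alternating group, then it is doubly transitive or $N\leq3$.
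\end{proof}

\begin{theorem}\label{theotower}
The map $q$ is birational to a tower of finite coverings of normal varieties
$$
Z_r\to Z_{r-1}\to\cdots\to Z_0=R
$$
in which each step has one of the following properties.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item It is unramified in codimension one.
\item Its Galois group has a transitive normal subgroup that is a finite real reflection group, acting on the orbit of a vector.
\end{enumerate}
\end{theorem}
\begin{proof}
Intermediate coverings correspond to blocks containing a fixed flag. Starting from $\Omega$, it is enough to subdivide any block $B$ with $|B|>1$ by a step of one of these kinds.

If $\Gamma_B^\circ$ is not transitive on $B$, then its orbits are smaller blocks. An inertia element that preserves $B$ preserves each of them, so the step has property (a). If $\Gamma_B^\circ$ is transitive on $B$, project the characteristic functions of the points of $B$ to the space $U$ of Lemma~\ref{lem7}. The fibers of this map are smaller blocks, and the step has property (b).
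\end{proof}

\section{Applications}\label{sec6}
Consider Schubert conditions $w_1,\dots,w_m$ on $\Fl(r_1,r_2;n)$ whose codimensions add up to the dimension of this manifold. Suppose that they have $N>1$ solutions for general reference flags.

\begin{corollary}
Theorem~\ref{theo1} and Proposition~\ref{prop9} hold for the Galois group of this Schubert problem. In particular, this group is either $S_N$ or not doubly transitive, and it has a subgroup of index $2$.
\end{corollary}
\begin{proof}
We use the dictionary of \cite{DSW}, with $m$ arms in place of three. Let $Q$ be the star whose arms are oriented toward the center, and let $\alpha$ take the values $1,2,\dots,n$ along each arm. A representation with injective arrows defines complete flags $F^1,\dots,F^m$ in $\C^n$. Such representations form a fiber bundle with connected fibers over the space of $m$-tuples of flags.

At the center, let $E_i$ have dimension $r_i$. At the $l$-th vertex of the $j$-th arm, let it have the dimension that $E_i\cap F^j_l$ has on the Schubert cell of $w_j$. The points of $Z$ at which the arrows are injective and the subspaces on the arms equal these intersections form a nonempty open set. This open set is the pullback of the incidence variety of the Schubert cells. So (\ref{eqzero}) holds, and the two coverings have the same monodromy group.
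\end{proof}

Whenever Vakil's method shows that such a Galois group contains the alternating group, it therefore shows that the group is symmetric. We can also describe exactly when the symmetric group occurs.

\begin{corollary}
We have $\Gamma=S_N$ if and only if all ordered pairs of distinct flags in $\Omega$ have the same relative position.
\end{corollary}
\begin{proof}
Each variety $W$ is irreducible. So the orbits of $\Gamma$ on $\Omega\times\Omega$ are the sets of pairs with a given relative position (compare \cite{SW}). The stated condition is thus double transitivity, and Theorem~\ref{theo1} applies.
\end{proof}

\begin{example}
Let $Q$ have two vertices joined by two parallel arrows, and let $\beta_i=(n_i,n_i)$, with $n_1+n_2+n_3=n$ and $n_1,n_3>0$. A general representation is a matrix pencil with $n$ distinct eigenvalues. A flag is a function $a:\{1,\dots,n\}\to\{1,2,3\}$ that takes the value $i$ exactly $n_i$ times, and $\Gamma=S_n$. We have
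$$
\kappa(a,c)=\sum_{j=1}^n(3-a(j))(3-c(j)).
$$
When the eigenvalues $k$ and $l$ collide, the inertia element is the transposition $\sigma=(k\,l)$. It moves every flag with $a(k)\neq a(l)$, and
$$
\kappa(a,c)-\kappa(a,\sigma c)=(a(l)-a(k))(c(l)-c(k)).
$$
So we can take $H=\{a\mid a(k)<a(l)\}$. The space $U$ of Lemma~\ref{lem7} is spanned by the functions $a\mapsto a(l)-a(k)$, which form a root system of type $A_{n-1}$. For $n_2=0$ we obtain every group in Theorem~\ref{theo1}(a). These are also the groups of the family of Schubert problems in \cite{V} that generalizes Derksen's example.
\end{example}

\begin{thebibliography}{99}
\bibitem{B} T.~Bozec, \emph{Irreducible components of the global nilpotent cone}, arXiv:1712.07362.
\bibitem{DSW} H.~Derksen, A.~Schofield, J.~Weyman, \emph{On the number of subrepresentations of a general quiver representation}, J. London Math. Soc. (2) {\bf 76} (2007), 135--147.
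\bibitem{F} J.~Fei, \emph{Flag varieties of general quiver representations: characteristic classes and semi-invariants}, arXiv:2607.12458.
\bibitem{HRS} D.~Happel, I.~Reiten, S.~Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. {\bf 120} (1996), no.~575.
\bibitem{H} J.~Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. {\bf 46} (1979), 685--724.
\bibitem{La} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. {\bf 57} (1988), 647--671.
\bibitem{Lu} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. {\bf 4} (1991), 365--421.
\bibitem{Lu2} G.~Lusztig, \emph{Introduction to Quantum Groups}, Birkh\"auser, 1993.
\bibitem{MSW} A.~Mart\'{\i}n del Campo, F.~Sottile, R.~Williams, \emph{Classification of Schubert Galois groups in $Gr(4,9)$}, arXiv:1902.06809.
\bibitem{M} F.~M\"unch, \emph{Reflective graphs, Ollivier curvature, effective diameter, and rigidity}, arXiv:2205.15857.
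\bibitem{RSSS} J.~Ruffo, Y.~Sivan, E.~Soprunova, F.~Sottile, \emph{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, Experiment. Math. {\bf 15} (2006), 199--221.
\bibitem{S} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. (3) {\bf 65} (1992), 46--64.
\bibitem{SW} F.~Sottile, J.~White, \emph{Double transitivity of Galois groups in Schubert calculus of Grassmannians}, arXiv:1312.5987.
\bibitem{SY} F.~Sottile, T.~Yahl, \emph{Galois groups in enumerative geometry and applications}, Expo. Math. {\bf 43} (2025), 125731.
\bibitem{V} R.~Vakil, \emph{Schubert induction}, Ann. of Math. (2) {\bf 164} (2006), 489--512.
\end{thebibliography}

\end{document}
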